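\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Below the exponent 4/3]{Below the Exponent 4/3 for Cubic Surfaces with Three Coplanar Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

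\begin{abstract}
We prove that a smooth cubic surface over $\Q$ with three coplanar rational lines and Picard rank three has $O(B^{4/3-\delta})$ rational points of height at most $B$ outside its lines, for some $\delta>0$. This saves a power over Heath-Brown's bound of 1997 for the general surface to which it applies. The Markoff surfaces provide explicit examples.
\end{abstract}

\maketitle

\section{Introduction}
\label{s1}

Counting the integers which, like $1729$, are sums of two cubes in two ways is the oldest instance of the following problem. Let $X\subset\P^3$ be a smooth cubic surface over $\Q$, let $H$ be the usual height, and put
\[
N_X(B)=\#\{x\in X(\Q):\ x\text{ lies on no line of }X,\ H(x)\leq B\}.
\]
When $X(\Q)\neq\emptyset$, Manin's conjecture~\cite{fmt} predicts that
\[
N_X(B)\sim c_XB(\log B)^{\rho-1},
\]
where $\rho$ is the Picard rank. Lower bounds of this order were found by Slater and Swinnerton-Dyer~\cite{ssd} for surfaces with two skew rational lines, by Sofos~\cite{sofos} for the Fermat surface, and by Frei, Loughran and Sofos~\cite{fls} for surfaces of large Picard rank.

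Upper bounds are much further from the truth. Hooley~\cite{hooley} obtained the exponent $\frac53+\epsilon$ for the Fermat surface, and Heath-Brown~\cite{hb97} showed that
\begin{equation}
\label{hb}
N_X(B)\ll_{X,\epsilon}B^{\frac43+\epsilon}
\end{equation}
whenever $X$ contains three coplanar rational lines. He later reached the same exponent for every smooth cubic surface under a hypothesis on ranks of elliptic curves~\cite{hb98}. Unconditionally, Salberger~\cite{sal} has the exponent $\frac{12}7+\epsilon$ in that generality.

The exponent in~\eqref{hb} is a natural limit. The three lines give three conic bundles, and each point lies on a conic whose parameter has height $O(B^{2/3})$. There are $B^{4/3}$ such conics. To do better, one must show that nearly all of them have no point of height at most $B$, although local conditions exclude all but a logarithmic proportion at best. Our main result does this for the general surface covered by~\eqref{hb}.

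\begin{thm}
\label{main}
Let $X$ be a smooth cubic surface over $\Q$ which contains three coplanar rational lines and has Picard rank $3$. There exists $\delta=\delta(X)>0$ such that
\[
N_X(B)\ll_X B^{\frac43-\delta}.
\]
\end{thm}

The three lines are independent in the Picard group, so $3$ is the least possible rank, and it is the generic one. These surfaces are not rational over $\Q$, by Iskovskikh~\cite{isk}. The theorem falls well short of the conjectured exponent $1$, and we do not compute $\delta$. Nor do we treat the special surfaces of larger rank, such as the Fermat surface. The rank hypothesis ensures that all the variables on a torsor have the same size.

The proof has three steps. In \S\S\ref{s2}--\ref{s4} we lift the points to an intersection of two quadrics in $\P^7$ and cover this by about $B$ quadric surfaces. On each quadric a point determines an Arakelov ideal class of a quadratic field. There are $B^{4/3}$ classes in all, so nothing has yet been gained. However, the classes form groups. In \S\ref{s5} we translate by small split primes, which forces many points into one class, where they have very small coordinates. In \S\S\ref{s6}--\ref{s7} we show that so many small points cannot all have the large common divisor demanded by the fifth singular fibre. The outcome is a form of Ekedahl's geometric sieve~\cite{eke}.

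Several ingredients have precedents. The first reduction is Heath-Brown's~\cite{hb97}, and the torsor is the one used by Salberger and by Browning and Swarbrick Jones~\cite{bsj}. The slicing of quadrics in \S\ref{s4} follows Browning and Heath-Brown~\cite{bhb18}. Translating by split primes is familiar from work on class groups, such as that of Ellenberg and Venkatesh~\cite{ev}. Lemma~\ref{inv} is in the spirit of the inverse sieve~\cite{walsh}, and auxiliary polynomials were used to bound common divisors by Corvaja and Zannier~\cite{cz}.

In \S\ref{s8} we apply Theorem~\ref{main} to a classical family.

\begin{thm}
\label{markoff}
Let $m\in\Q$ be such that neither $m-4$ nor $m(m-4)$ is a square. Then the Markoff surface
\[
X:\quad x_0(x_1^2+x_2^2+x_3^2)-x_1x_2x_3=mx_0^3
\]
satisfies $N_X(B)\ll_m B^{\frac43-\delta}$ for some $\delta=\delta(m)>0$.
\end{thm}

\textbf{Notation}: Implied constants may depend on $X$. In \S\S\ref{s2}--\ref{s7} the number $B$ tends to infinity along a sequence, and $A=B^{1/3}$. We write $U\preceq V$ for $U\leq A^{o(1)}V$, uniformly in the points under consideration. We write $U\approx V$ for $U\preceq V\preceq U$. An algebraic number, polynomial or variety of bounded degree is \emph{tame} if its absolute height is $A^{O(1)}$, and \emph{small} if this height is $\preceq1$. We use freely that, in bounded degree, heights of polynomials are multiplicative up to constants, and that the components of a variety with small equations are small. A non-zero tame number is a unit above all but $O(\log A)$ primes. The dual of a lattice $\Lambda$ is $\Lambda^*$.

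\section{Passing to a torsor}
\label{s2}

Suppose that Theorem~\ref{main} fails for $X$. Then, along some sequence, the set $\cS$ counted by $N_X(B)$ is \emph{large}, by which we mean $\#\cS\succeq A^4$. We shall repeatedly pass to subsequences and to large subsets of $\cS$. In particular, suppose that a quantity between $A^{-O(1)}$ and $A^{O(1)}$ is attached to each point. By a dyadic decomposition we may assume that it is $\approx A^\vartheta$ for a constant $\vartheta$.

Let $l_1,l_2,l_3$ be the three lines and let $\pi_i:X\to\P^1$ be the conic bundle residual to $l_i$. A non-singular integral ternary form of determinant $d$, whose $2\times2$ minors have bounded common divisor, has
\[
\ll_\epsilon |d|^\epsilon\big(1+(R_1R_2R_3/|d|)^{1/3}\big)
\]
primitive zeros in a box with sides $R_i\geq1$; see~\cite[Lemmas 2.5 and 2.6]{bhb18}. Hence a smooth fibre of $\pi_i$, over a point $(s:t)$ of height about $T$, contains $\preceq 1+B(T|d(s,t)|)^{-1/3}$ points of $\cS$. Here $d$ is a separable quintic form. Roth's theorem gives $|d(s,t)|\gg_\epsilon T^{3-\epsilon}$, which we use for the $O(T)$ pairs nearest to the zeros of $d$. It follows that $\sum|d(s,t)|^{-1/3}\ll T^{1/3}$ over a dyadic range. Therefore any $n$ fibres contain $\preceq n+B$ points of $\cS$.

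We may thus assume that $H(\pi_i(x))\succeq A^2$ for each $i$. Since $\prod_iH(\pi_i(x))\asymp H(x)^2$, this forces $H(\pi_i(x))\approx A^2$ and $H(x)\approx A^3$. The height of $x$ relative to each $l_i$ is then $\approx A$. Conjugate divisor classes give comparable heights at rational points, and the $l_i$ span $\mathrm{Pic}(X)\otimes\Q$. Hence
\begin{equation}
\label{heights}
\text{every geometric divisor class of degree $n$ gives $x$ height }\approx A^n.
\end{equation}

Write $\pi_1(x)=(s:t)$ with $s,t$ coprime, where $s=0$ is the fibre $l_2+l_3$. Let the other singular fibres be $E_i+E_i'$, lying over $t=\theta_is$ for $1\leq i\leq4$. Put $\Delta(\tau)=\prod(\tau-\theta_i)$. We keep one point of $\cS$ on each fibre of $\pi_1$ that meets it. The set remains large. After discarding sparse sets of pairs $(s,t)$, we may assume that $(s:t)$ avoids any fixed finite set and that
\begin{equation}
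\label{generic}
|s|\approx|t-\theta_is|\approx A^2,\qquad \prod_{p\leq(\log A)^3}p^{v_p(s)}\preceq1.
\end{equation}

The lines $E_i$ and $E_i'$ are Galois conjugate. Otherwise the sum of the conjugates of $E_i$ would have non-zero intersection with $E_i-E_i'$, which is orthogonal to $l_1,l_2,l_3$.

Let $k$ be a Galois number field over which all the lines are defined, and put $E_5=l_2$, $E_5'=l_3$. After exchanging $E_1$ and $E_1'$ if necessary, the contraction of $E_1,\dots,E_5$ is $\P^1\times\P^1$, with coordinates $(s:t)$ and $(u:v)$. We arrange that $E_5$ lies over $s=u=0$. Then $E_i$ lies over $t-\theta_is=v-\mu_iu=0$ for $i\leq 4$, with distinct $\mu_i\in k$.

From now on, statements about ideals of $k$ are understood up to factors from a fixed finite set. We put $|\fa|=(\Nm\fa)^{1/[k:\Q]}$. By~\eqref{heights} we can represent $(u:v)$ at $x$ by coprime $u,v\in\cO_k$ whose conjugates are $\preceq A^2$. Let $\fa_i$ be the ideal generated by the values, at primitive coordinates of $x$, of the linear forms defining $E_i$. Define $\fa_i'$ likewise. Weil's decomposition theorem shows that $\fa_1,\dots,\fa_5$ are pairwise coprime and that
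\begin{equation}
\label{ideals}
(t-\theta_is)=\fa_i\fa_i',\quad \fa_i\mid v-\mu_iu\quad(i\leq4),\qquad (s)=\fa_5\fa_5',\quad (s,u)=\fa_5.
\end{equation}
By~\eqref{heights} we have $|\fa_i|,|\fa_i'|\preceq A$. Then~\eqref{generic} gives $|\fa_i|\approx A$ for all $i\leq5$.

Let $K=\Q[\tau]/(\Delta)$, with $\theta$ the class of $\tau$. Let $K'$ be the quadratic \'etale $K$-algebra attached to the eight lines $E_i,E_i'$ with $i\leq4$, and denote its corresponding embeddings by $a_i,b_i$. Above each factor of $K$ there is a single field. By the finiteness of the class number and the unit theorem, there is a primitive $\alpha\in\cO_{K'}\cong\Z^8$ with
\[
(a_i(\alpha))=\fa_i,\qquad |a_i(\alpha)|\asymp|b_i(\alpha)|\asymp|t-\theta_is|^{1/2}.
\]
Thus $|\alpha|\approx A$ and
\begin{equation}
\label{torsor}
\Nm_{K'/K}\,\alpha=\kappa\,(t-\theta s),
\end{equation}
with $\kappa$ in a finite subset of $K^*$. We may assume that $\kappa$ is fixed, and we identify each $x\in\cS$ with its vector $\alpha$.

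Eliminating $s$ and $t$ from~\eqref{torsor} gives a smooth intersection $Y\subset\P^7$ of two quadrics. Its pencil consists of the forms
\begin{equation}
\label{pencil}
\Tr_{K/\Q}\left(\frac{\lambda(\theta)\,\Nm_{K'/K}\,\alpha}{\kappa\,\Delta'(\theta)}\right),\qquad \deg\lambda\leq1.
\end{equation}
Taking $\lambda=-\tau^2$ gives a quadratic form equal to $s$ on $Y$, which we also call $s$. All these forms are invariant under the torus which acts by $(a_i,b_i)\mapsto(\zeta_ia_i,\zeta_i^{-1}b_i)$. Each fibre of $(s:t)$ on $Y$, other than the four with $t=\theta_is$, is a single geometric orbit of this torus.

\begin{lem}
\label{split}
The pencil~\eqref{pencil} contains a non-singular form which is hyperbolic over $\Q$.
\end{lem}

\begin{proof}
Fix a solution $(\alpha_0,s_0,t_0)$ of~\eqref{torsor} coming from $\cS$, and take $\lambda=t_0-\tau s_0$. After multiplying the variable by $\alpha_0/\kappa$, the form becomes $\Tr_{K/\Q}(\Nm_{K'/K}/\Delta'(\theta))$.

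Let $\varphi$ be the norm form of the quaternion algebra over $\Q(\tau)$ attached to the generic fibre of $\pi_1$. This algebra ramifies only at the zeros of $\Delta$, with residue $K'/K$. Hence the second residue of $\Delta\varphi$ at these places, relative to the uniformiser $\Delta$, is $\Nm_{K'/K}$. Its second residue vanishes at every other place, including infinity, since $\Delta$ has even degree. Scharlau's reciprocity law~\cite[Ch.~IX, \S4]{lam} says that the transfers of the second residues sum to zero in the Witt group of $\Q$. Here that sum is $\Tr_{K/\Q}(\Nm_{K'/K}/\Delta'(\theta))$.
\end{proof}

\section{Covering by quadric surfaces}
\label{s3}

Choose an integral basis $Q_1,Q_2$ of the pencil with $Q_1$ as in Lemma~\ref{split}. We recall the geometry of triality~\cite{bs}. There are a second split quadric $\mathcal Q'\subset\P^7$ and a bilinear product $\alpha\beta$, given by multiplication of split octonions, with the following property. The map $\beta\mapsto\{\alpha:\alpha\beta=0\}$ is an isomorphism over $\Q$ from $\mathcal Q'$ onto one family of maximal isotropic subspaces of $Q_1$, and the Pl\"ucker bundle pulls back to $\cO(2)$. The same holds with the two quadrics exchanged.

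For primitive isotropic $\alpha,\beta\in\Z^8$ we therefore have lattices of rank four,
\[
\Lambda_\beta=\{\alpha'\in\Z^8:\alpha'\beta=0\},\qquad \Lambda'_\alpha=\{\beta'\in\Z^8:\alpha\beta'=0\},
\]
of covolumes $\asymp|\beta|^2$ and $\asymp|\alpha|^2$. Let $q_\beta$ be the restriction of $Q_2$ to $\Lambda_\beta$, and let $\det q_\beta$ be the determinant of its bilinear form.

After rescaling and relabelling over $\overline\Q$ we have $Q_1=\sum a_ib_i$ and $Q_2=\sum\rho_ia_ib_i$, with distinct $\rho_i$. The general member of our family is $b_i=\sum_jz_{ij}a_j$ with $(z_{ij})$ skew-symmetric. Linear coordinates for $\beta$ are then $1$, the six $z_{ij}$, and the Pfaffian. We call these the \emph{spinor coordinates}. Each of them vanishes exactly when $\Lambda_\beta\otimes\overline\Q$ meets a certain $4$-space, obtained by setting one of $a_i,b_i$ equal to zero for every $i$. Hence Galois permutes the eight coordinate hyperplanes and fixes none of them.

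In this chart $q_\beta=\sum_{i<j}m_{ij}a_ia_j$, where $m_{ij}=(\rho_i-\rho_j)z_{ij}$. Its determinant is
\[
y_1^2+y_2^2+y_3^2-2y_1y_2-2y_1y_3-2y_2y_3,\qquad (y_1,y_2,y_3)=(m_{12}m_{34},m_{13}m_{24},m_{14}m_{23}).
\]
The four products of complementary spinor coordinates span a Galois-stable space of dimension three on $\mathcal Q'$. Let $f=(f_1,f_2,f_3)$ be an integral basis for it. We conclude that, up to a square from a fixed finite set,
\begin{equation}
\label{Phi}
\det q_\beta=\Phi(f(\beta))
\end{equation}
for a non-singular rational ternary quadratic form $\Phi$.

We call $\beta$ \emph{degenerate} if a spinor coordinate vanishes or if $\det q_\beta$ is a square, possibly zero. Otherwise we attach to $\beta$ the quadratic field $L=\Q(\sqrt{\det q_\beta})$, with discriminant $D_L$, and put $D=|D_L|$.

\begin{lem}
\label{betas}
Let $1\leq b\leq A$ and consider the primitive $\beta\in\mathcal Q'$ with $|\beta|\leq b$. At most $\preceq b^4$ of them are degenerate. At most $\preceq b^2R/\sqrt D$ of the others have a given field $L$ and satisfy $|\det q_\beta|\leq R^2$.
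\end{lem}

\begin{proof}
If one spinor coordinate vanishes, then at least two do. So $\beta$ lies in a fixed rational subspace of dimension at most six. The equation of $\mathcal Q'$ has rank at least four on this subspace if the dimension is six, and is non-zero on it if the dimension is five. In all cases there are $\preceq b^4$ such $\beta$.

Otherwise $f(\beta)$ determines four non-zero products. By the divisor bound in a fixed number field, it determines $\beta$ up to $\preceq1$ choices. Moreover $\Phi$ takes any given value at $\preceq b^2$ vectors $f\ll b^2$. To see this, diagonalise $\Phi$, fix one variable and count representations by a binary form. Finally, $O(R/\sqrt D)$ values correspond to $L$, and $O(b^2)$ values are squares.
\end{proof}

\begin{lem}
\label{trivial}
Every $\Lambda_\beta$ contains $\preceq A^2$ points of $\cS$. If $\beta$ is non-degenerate and $|\beta|\approx A^{1/2}$, then $\Lambda_\beta$ contains $\preceq A^{15/8}$ such points.
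\end{lem}

\begin{proof}
We first show that no rational plane in $Y$ contains two points of $\cS$. On such a plane $s$ and $t$ would span a pencil of conics with the four singular members $a_ib_i$. Every member would then be singular, so the pencil would have a common singular point or a common factor. At a common singular point all the $a_i,b_i$ vanish, which is absurd. A common factor is a rational linear form proportional to $a_i$ or $b_i$, and hence to both by conjugacy. Then all four members coincide, which is also absurd.

Use coordinates $y_i$ in a reduced basis of $\Lambda_\beta$. If $q_\beta$ has rank at least three, the first bound is the uniform estimate~\cite[Th.~2]{hb02}. Otherwise its rational zeros lie on a line, or on at most two rational linear spaces in $Y$ of dimension at least two, and the bound follows from the above.

For the second bound let $1\ll\lambda_1\leq\dots\leq\lambda_4$ be the successive minima. Their product is $\approx A$, and $|y_i|\preceq A/\lambda_i$. The quadric contains no rational line. For each $(y_3,y_4)$, the Bombieri--Pila bound~\cite{bp} therefore leaves $\preceq(A/\lambda_1)^{1/2}$ primitive zeros. Since $\lambda_3\lambda_4\succeq(A/\lambda_1)^{2/3}$ and $\lambda_1\preceq A^{1/4}$, the total is $\preceq A^2(A/\lambda_1)^{-1/6}\preceq A^{15/8}$.
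\end{proof}

\begin{lem}
\label{choice}
Let $\alpha\in\cS$ and suppose that all the minima of $\Lambda'_\alpha$ are $\approx A^{1/2}$. Then $\Lambda'_\alpha$ contains a primitive non-degenerate $\beta$ with $|\beta|\approx A^{1/2}$ and the following properties.
\begin{enumerate}
\item The curve $q_\beta=s=0$ in $\P(\Lambda_\beta\otimes\Q)$ is smooth.
\item Modulo each prime $p>(\log A)^3$ dividing $s(\alpha)$, the form $q_\beta$ is non-singular and $s|_{\Lambda_\beta}$ is not a multiple of it.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal R(\beta)$ be the product of the spinor coordinates, of $\Phi(f(\beta))$, and of the discriminant of the binary quartic $\det((\xi s+\eta Q_2)|_{\Lambda_\beta})$. We regard it as an integral form on $\mathcal Q'$. Its zero set is invariant under the torus.

The fourfold $Y\cap\{s=0\}$ is given by the proportionality of the four products $a_ib_i$ to a fixed vector. It is singular only where $t=0$ and two pairs $(a_i,b_i)$ vanish, which is a curve. By Kleiman's transversality theorem~\cite{kl}, a general $\Lambda_\beta$ meets the fourfold in a smooth curve not contained in $t=0$. The locus $s=0$, $t\neq0$ is one orbit. Hence $\mathcal R$ is not identically zero on $\Lambda'_{\alpha'}$ for any $\alpha'$ in this locus. The same holds in every sufficiently large characteristic. In particular, $\mathcal R$ is a non-zero polynomial on $\Lambda'_\alpha$ modulo each of the primes in (2). By~\eqref{generic} there is at least one such prime.

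Next, the lines of $Y$ through a general point form a smooth intersection of two quadrics in $\P^4$, because such lines are free~\cite[II.3]{kollar}. This surface is irreducible. Each line lies in $\Lambda_\beta$ for a $\P^1$ of values of $\beta$. The resulting incidence variety is irreducible, and it is generically the double cover of $\P(\Lambda'_\alpha)$ given by $\sqrt{\det q_\beta}$. Using the torus again, we see that $\Phi\circ f$ is not a square on $\Lambda'_\alpha\otimes\overline\Q$, provided that $(s:t)$ avoids a finite set.

This quartic is tame in a reduced basis of $\Lambda_\alpha'$. It therefore remains geometrically a non-square modulo some sufficiently large prime $p_0\ll\log A$. By Weil's bound it is a quadratic non-residue on at least a third of the classes modulo $p_0$.

Now take combinations of the reduced basis with coefficients in $[1,(\log A)^3]$. For each of the $O(\log A)$ primes in (2), the proportion with $p\mid\mathcal R$ is $O((\log A)^{-3})$. Some combination therefore avoids all these primes and gives a non-residue modulo $p_0$. Its primitive part is the required $\beta$.
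\end{proof}

\section{Counting points on the quadrics}
\label{s4}

Fix a tame non-degenerate $\beta$ such that $\Lambda=\Lambda_\beta$ meets $\cS$, and write $q=q_\beta$. Embed $\Lambda$ in a maximal lattice $\cM$ on which $q$ is integral. Since $q$ is isotropic, $\cM$ splits off a hyperbolic plane. The complement is a maximal binary lattice, and so is an ideal $\fc$ of $\cO_L$. Thus, by a tame change of variables,
\[
\cM=\Z\oplus\Z\oplus\fc,\qquad q(y_1,y_2,z)=y_1y_2-c\,\Nm z,\qquad c_0:=|c|\,\Nm\fc\in\Z.
\]
Putting $\iota=c_0[\cM:\Lambda]$, we have $|\det q|=\iota^2D$. The rational points of the quadric correspond bijectively to $\P^1(L)$ through
\[
\nu(\psi)=(\Nm\psi_1,\ c\,\Nm\psi_2,\ \overline\psi_1\psi_2),\qquad\psi=(\psi_1,\psi_2)\in L^2.
\]
The \emph{content} of $\psi$ is the ideal $\fg(\psi)=\psi_1\cO_L+\psi_2\fc^{-1}$.

Suppose that $\fg(\psi)=\fb$. The ideals $\mathfrak u=\psi_1\fb^{-1}$ and $\mathfrak v=\psi_2(\fb\fc)^{-1}$ are coprime. The vector $\nu(\psi)/\Nm\fb$ is $g$ times a primitive vector of $\cM$, for a positive integer $g$ dividing $\overline{\mathfrak u}\mathfrak u$, $\overline{\mathfrak u}\mathfrak v$ and $c_0\Nm\mathfrak v$. It follows that
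\begin{equation}
\label{g}
g\mid c_0,\qquad \psi\in g\fb\oplus\fb\fc.
\end{equation}

Let $|\cdot|_*$ be the majorant of $q$ obtained by replacing the eigenvalues of its bilinear form by their absolute values. Then $|y|_*\ll|y|$. There are norms $\|\cdot\|_1,\|\cdot\|_2$ at the two embeddings $\sigma_1,\sigma_2$ of $L$ such that
\begin{equation}
\label{norms}
|\nu(\psi)|_*=\|\psi\|_1\|\psi\|_2,\qquad |c|^{1/2}|\sigma_j\det(\psi,\psi')|\leq\|\psi\|_j\|\psi'\|_j.
\end{equation}
Indeed, $\|\psi\|_j^2=|\sigma_j\psi_1|^2+|c||\sigma_j\psi_2|^2$ gives one majorant, and $\mathrm{SL}_2(L\otimes\R)$ acts transitively on the majorants. These norms are within a factor $A^{O(1)}$ of the standard ones. If $\psi$ represents a point of $\cS$, then
\begin{equation}
\label{size}
\|\psi\|_1\|\psi\|_2\preceq gA\,\Nm\fb.
\end{equation}
For $\lambda>0$ we put $\|\psi\|_{(\lambda)}^2=\lambda^{-1}\|\psi\|_1^2+\lambda\|\psi\|_2^2$. When $L$ is imaginary we always take $\lambda=1$.

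Given $\Q$-independent $\phi,\phi'\in g\fb\oplus\fb\fc$, where $g\mid c_0$, define a linear form $\gamma_{\phi,\phi'}$ on $\Lambda\otimes\Q$ by
\[
\gamma_{\phi,\phi'}(\nu(\psi))=\frac{c}{\Nm\fb}\,\Tr_{L/\Q}\left(\frac{\det(\psi,\phi)\,\overline{\det(\psi,\phi')}}{\sqrt{D_L}}\right).
\]
This form is non-zero, is alternating in $\phi,\phi'$, and vanishes on $\nu(\Q\phi+\Q\phi')$. Evaluating on an orthogonal basis of $\R\phi+\R\phi'$ and using~\eqref{norms}, we find that
\begin{equation}
\label{area}
|\gamma_{\phi,\phi'}|\ll\frac{\|\phi\wedge\phi'\|_{(\lambda)}}{\sqrt D\,\Nm\fb}.
\end{equation}
Its values on $\nu(\cO_L\oplus\fc)$, and hence on $\Z\oplus0\oplus\fc$, lie in $c_0\Z$. Its value at $(0,1,0)$ is $\Tr(\phi_1\overline{\phi_1'}/\sqrt{D_L})/\Nm\fb$, which lies in $g^2\Z$. Therefore
\begin{equation}
\label{Gamma}
g^{-1}\gamma_{\phi,\phi'}\in\Gamma_g:=\{\gamma\in\cM^*:\ (c_0/g)\mid\gamma(1,0,0),\ \ g\mid\gamma(0,1,0)\}.
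\end{equation}
The lattice $\Gamma_g$ has index $\iota$ in $\Lambda^*$. For primitive $\gamma\in\Lambda^*$, let $j(\gamma)$ be the least $j\geq1$ such that $j\gamma$ lies in some $\Gamma_g$.

\begin{lem}
\label{conic}
For primitive $\gamma\in\Lambda^*$, the number of $\alpha\in\cS\cap\Lambda$ with $\gamma(\alpha)=0$ is
\[
\preceq1+\frac{A}{\sqrt D\,j(\gamma)\,|\gamma|}.
\]
\end{lem}

\begin{proof}
We may suppose that there are three such points. Choose tame representatives with $\psi''=\psi+\psi'$. Then the conic $q=\gamma=0$ is the image of the plane $U=\Q\psi+\Q\psi'$.

Represent its points by primitive vectors of $U\cap(\cO_L\oplus\fc)$. If $e,e'$ is a basis of this lattice, their contents divide the non-zero tame ideal $\det(e,e')\fc^{-1}$. So the points fall into $\preceq1$ classes, in each of which $\fb$ and $g$ are fixed and $\|\psi\|_1/\|\psi\|_2\asymp\lambda$ for a fixed $\lambda$.

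By~\eqref{g} and~\eqref{size}, one class consists of pairwise non-proportional vectors of $U\cap(g\fb\oplus\fb\fc)$ in a disc of area $\preceq gA\,\Nm\fb$. Applying~\eqref{area} and~\eqref{Gamma} to a basis of this lattice shows that its covolume is $\gg g\,j(\gamma)|\gamma|\sqrt D\,\Nm\fb$. The lemma follows.
\end{proof}

\begin{lem}
\label{good}
After passing to a large subset, we can assign to each $\alpha\in\cS$ a vector $\beta$ as in Lemma~\ref{choice} so that the following hold.
\begin{enumerate}
\item We have $D\approx A^2$ and $\iota\approx1$, and $|y|_*\approx|y|$ on $\Lambda_\beta\otimes\R$.
\item Each $\beta$ is assigned to $\preceq A$ points, and $\preceq A^3$ vectors $\beta$ occur.
\item Every non-zero $\gamma\in\Lambda_\beta^*$ with $\gamma(\alpha)=0$ satisfies $|\gamma|\succeq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta$ be non-degenerate, with $|\beta|\approx b\preceq A^{1/2}$. The lattice $\Lambda^*$ has covolume $\approx b^{-2}$, and all its minima are $O(1)$. It therefore has $\preceq b^2r^4$ vectors of length at most $r$ when $r\geq1$, and $\preceq1+b^2r^2$ primitive ones when $r\leq1$. Let $\lambda_4\preceq b^2$ be the last minimum of $\Lambda$. Summing over primitive vectors, we get
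\begin{equation}
\label{sum}
\sum_{|\gamma|\leq r}\frac1{|\gamma|}\preceq
\begin{cases}
b^2r^3&\text{if }r\geq1,\\
\lambda_4+b^2r&\text{if }r\leq1.
\end{cases}
\end{equation}
By Minkowski's theorem, each $\alpha\in\cS\cap\Lambda$ is annihilated by a primitive $\gamma$ with $|\gamma|\preceq(A/b^2)^{1/3}$. Since $\sqrt D\preceq b^2$, Lemma~\ref{conic} now gives
\begin{equation}
\label{quadric}
\#(\cS\cap\Lambda)\preceq A^2/\sqrt D.
\end{equation}

First let $\beta$ be a shortest vector of $\Lambda'_\alpha$. We may assume that $|\beta|\approx b$ for all $\alpha$, with $b\preceq A^{1/2}$. Lemmas~\ref{betas} and~\ref{trivial} and the bound~\eqref{quadric} give
\[
\#\cS\preceq A^2b^4+\sum_{D\preceq b^4}\frac{b^4}{\sqrt D}\cdot\frac{A^2}{\sqrt D}\preceq A^2b^4.
\]
Hence $b\approx A^{1/2}$, and so all the minima of $\Lambda_\alpha'$ have this size. We now replace $\beta$ by the vector given by Lemma~\ref{choice}.

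The same summation, with a smaller $R$ in Lemma~\ref{betas}, shows that we may assume $|\det q|\approx A^2$. The eigenvalues of $q$ are then $\approx1$, so $|y|_*\approx|y|$.

There are $\preceq A^{2.08}$ vectors $\beta$ for which $\Lambda_\beta$ has a non-zero vector of length at most $A^{0.01}$. Indeed, each of the $O(A^{0.08})$ short vectors confines $\beta$ to a lattice of rank four. By Lemma~\ref{trivial} we may discard these $\beta$. Then $\lambda_4\preceq A^{0.97}$, and all the minima of $\Lambda^*$ are $O(A^{-0.01})$.

Suppose next that $\iota\approx A^\vartheta$ with $\vartheta>0$. Fix $\xi>0$, sufficiently small in terms of $\vartheta$. For given $g$ and $j$, the condition $j\gamma\in\Gamma_g$ defines a sublattice of index $I\geq\iota/j^4$. By Hermite normal form, this sublattice contains a proportion $O(I^{-1/4}+A^{-0.01})$ of the vectors of $\Lambda^*$ in any ball of radius at least one about the origin. Hence only $\preceq A^{1-2\xi}$ vectors with $|\gamma|\preceq1$ have $j(\gamma)\leq A^\xi$. Treating the range $|\gamma|\leq A^{-\xi}$ by~\eqref{sum}, we obtain
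\[
\sum_{|\gamma|\preceq1}\frac1{j(\gamma)|\gamma|}\preceq A^{1-\xi},\qquad\text{so that}\qquad\#(\cS\cap\Lambda)\preceq A+\frac{A^{2-\xi}}{\sqrt D}.
\]
Summing over $D\approx A^{2-2\vartheta}$ by Lemma~\ref{betas} gives $\#\cS\preceq A^{4-\vartheta}+A^{4-\xi}$, a contradiction. This proves (1). Part (2) follows from~\eqref{quadric} and Lemma~\ref{betas}.

Finally, suppose that each $\alpha$ is annihilated by some non-zero $\gamma$ with $|\gamma|\preceq A^{-\vartheta}$, where $\vartheta>0$. Then Lemma~\ref{conic} and~\eqref{sum} allow only $\preceq A^{0.97}+A^{1-\vartheta}$ points for each $\beta$. This is again a contradiction, which proves (3).
\end{proof}

\section{Amplification by split primes}
\label{s5}

Choose $P\geq A^{1/\log\log A}$ with $P=A^{o(1)}$. We take $P$ so large that every factor $A^{o(1)}$ met so far, and every power of $\log A$, is $P^{o(1)}$.

Take $m\ll\log\log A$ with $P^m\geq A^6$, and apply the multiplicative large sieve to $(\sum_{P<p\leq2P}\chi(p))^m$. It shows that all but $O(m\log P)^m\preceq1$ of our fields have at least $P_0=\lfloor P/(10\log P)\rfloor$ split primes in $(P,2P]$. By Lemmas~\ref{betas} and~\ref{good}, each field accounts for $\preceq A^2$ points, so we may discard the exceptions. For each remaining field we fix a set $\mathcal P_L$ of $P_0$ prime ideals, lying above \emph{distinct} split primes in $(P,2P]$.

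The group $L^*$ acts on pairs $(\fb,\lambda)$ by $\xi(\fb,\lambda)=(\xi\fb,|\sigma_1\xi/\sigma_2\xi|\lambda)$. By the class number formula there are $O(\sqrt D\log D)$ pairs such that every pair is equivalent to one of them, up to a factor $2$ in $\lambda$. By Minkowski's theorem we may choose them with $\fb$ integral and with $\Nm\fb,\lambda^{\pm1}\leq A^{O(1)}$. A \emph{cell} $\cC$ consists of a vector $\beta$ together with one of these pairs. There are at most $A^4P^{o(1)}$ cells. We say that $\psi\in L^2$ lies in $\cC$ with \emph{index} $\fn$ if
\[
\fg(\psi)=\fn\fb,\qquad\|\psi\|_1/\|\psi\|_2\asymp\lambda.
\]

Each $x\in\cS$ has a representative $\psi$ of index $(1)$ in some cell $\cC_0$, and we fix one. For every cell $\cC$ and every $\fp\in\mathcal P_L$, fix $\xi\in L^*$ and a cell $\cC*\fp$ such that $\xi(\fp^{-1}\fb,\lambda)$ is the pair of $\cC*\fp$, up to a factor $2$ in $\lambda$. If $\psi$ lies in $\cC$ with index $\fn$, then $\xi\psi$ lies in $\cC*\fp$ with index $\fn\fp$.

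For $0\leq r\leq3$, a \emph{tuple of level $r$} is $(x,\fp_1,\dots,\fp_r)$, with $x\in\cS$ and $\fp_i\in\mathcal P_L$. By iteration it has a cell $\cC_r=\cC_{r-1}*\fp_r$ and a vector $\psi$ of index $\fp_1\cdots\fp_r$ in that cell, representing $x$. All probabilities below refer to a uniformly random tuple.

We equip the lattice $\mathsf W=\fb\oplus\fb\fc$ of a cell with the norm
\[
|\psi|_\cC=\|\psi\|_{(\lambda)}/\sqrt{A\,\Nm\fb}.
\]
Let $w\in\Z^4$ denote the coordinates of $\psi$ in a reduced basis of $\mathsf W$.

\begin{lem}
\label{cell}
Let $\cC$ be a cell containing a tuple of level $r\leq3$.
\begin{enumerate}
\item Its tuples of level $r$ have $|w_i|\leq R_i$, where $R_i\geq1$ and $\prod R_i\leq P^{2r+o(1)}$.
\item At most $P^{o(1)}$ of them have given $\fp_1,\dots,\fp_r$.
\item For each of them, the line $L\psi\subset\P^3$ has height $\approx A$ in the coordinates $w$.
\item The map $\nu_\cC=[\cM:\Lambda]\,\nu/\Nm\fb$ from $\Z^4$ to $\Z^8$ is given by integral quadratic forms with coefficients $\preceq A$. For each tuple, $\nu_\cC(w)$ is a small integer multiple of $\alpha$.
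\end{enumerate}
\end{lem}

\begin{proof}
The covolume of $\mathsf W$ is $\asymp c_0D/A^2=P^{o(1)}$. The vector $\psi$ of a tuple is primitive in $\mathsf W$, and $|\psi|_\cC\leq P^{r/2+o(1)}$ by~\eqref{size}. If $\phi\in\mathsf W$ is independent of $\psi$, then $\gamma_{\psi,\phi}$ lies in $\Lambda^*$ and annihilates $\alpha$. Hence $|\psi\wedge\phi|_\cC\geq P^{-o(1)}$, by~\eqref{area} and Lemma~\ref{good}(3).

The projection of $\mathsf W$ orthogonal to $\psi$ thus has three minima, each at least $P^{-o(1)}/|\psi|_\cC$, with product $P^{o(1)}/|\psi|_\cC$. It follows that all the minima of $\mathsf W$ are at most $P^{r/2+o(1)}$. This proves (1). Together with~\eqref{norms} and Lemma~\ref{good}(1), it also proves (4).

For (2), apply the same argument with $r=0$ to the pair $(\fn\fb,\lambda)$, where $\fn=\fp_1\cdots\fp_r$. For (3), note that $L\psi\cap\mathsf W=\fn^{-1}\psi$ has covolume $\asymp\sqrt D\,|\psi|_\cC^2/\Nm\fn\approx A$.
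\end{proof}

There are at least $A^4P^{r-o(1)}$ tuples of level $r$. Comparing this with the number of cells and using Lemma~\ref{cell}(2), we find for $1\leq r\leq 3$ that, with probability $1-o(1)$,
\begin{equation}
\label{spread}
\begin{gathered}
\text{$\cC_r$ contains at least $P^{r-o(1)}$ tuples of level $r$,}\\
\text{and at most $P^{r-1+o(1)}$ of these have any given $\fp_r$.}
\end{gathered}
\end{equation}
It is here that the failure of Theorem~\ref{main} is exploited.

Over $\overline\Q$ we may use $(\psi,\overline\psi)$ as linear coordinates in place of $w$. By a \emph{form} we now mean a non-zero polynomial $G(\psi,\overline\psi;u,v)$ which is homogeneous in $(\psi,\overline\psi)$ and in $(u,v)$. It is \emph{invariant} if it is homogeneous in $\psi$ and in $\overline\psi$ separately. We evaluate it at a tuple using the vector $\psi$ and the coordinates $(u,v)$ of $x$.

\begin{lem}
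\label{inv}
Let $r\in\{1,2\}$. Suppose that forms $G_\cC$ of bounded degree are attached to the cells, and that $G_{\cC_{r+1}}$ vanishes at a tuple of level $r+1$ with probability $\gg1$. Then the same holds at level $r$ for some invariant forms of bounded degree. If the original forms do not involve $(u,v)$, neither do the new ones.
\end{lem}

\begin{proof}
By Cramer's rule we may replace each $G_\cC$ by a tame form over $kL$ of the same degrees, vanishing at the same tuples. Call $p$ bad for $\cC$ if $\fb$, $\fc$ or some non-zero coefficient of $G_\cC$ is not a unit above $p$. There are $P^{o(1)}$ bad primes. By~\eqref{spread}, the probability that $\fp_{r+1}$ lies above a prime which is bad for $\cC_{r+1}$ is $o(1)$.

Fix a prime $\mathfrak P$ of $kL$ above each $\fp\in\mathcal P_L$. Suppose that $\fp=\fp_{r+1}$ is not bad. Then $\psi\equiv0$ and $\overline\psi\not\equiv0$ modulo $\mathfrak P$, because $\overline\fp\notin\mathcal P_L$. Let $G^0$ be the part of $G_{\cC_{r+1}}$ of lowest degree in $\psi$. If $G_{\cC_{r+1}}$ vanishes at the tuple, then $G^0$ vanishes at the reduction of
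\[
([\psi],[\overline\psi],[u:v])\in(\P^1)^3
\]
modulo $\mathfrak P$. This point depends only on $x$. The reduction of $G^0$ is non-zero and depends only on $(\cC_r,\fp)$. After multiplying by a monomial, we may assume that it has a fixed tridegree $(n,n,n)$.

Put $m=(n+1)^3$. Choose $\cC_r$ according to its distribution. Then choose independently $m$ tuples of level $r$ in it and one prime $\fp$. By H\"older's inequality, with probability $\gg1$ all $m$ points lie on one surface of tridegree $(n,n,n)$ modulo $\mathfrak P$. The $m\times m$ determinant of the monomials at these points is tame and does not depend on $\fp$. If it is non-zero, only $P^{o(1)}$ choices of $\fp$ are possible. Hence the determinant vanishes with probability $\gg1$.

So for some $j\leq m$, with probability $\gg1$, the $j$th row depends on the earlier rows. The $j$th point then lies on a surface chosen in advance through the earlier points. Fixing the most favourable earlier points in each cell gives the required forms. The same proof with $(\P^1)^2$ gives the last assertion.
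\end{proof}

An invariant surface in $\P^3$ is defined by a form of some bidegree $(j,j')$ in $(\psi,\overline\psi)$. In any cell containing a tuple, with heights measured in the coordinates $w$,
\begin{equation}
\label{rigid}
\text{a small reduced invariant surface has $j\leq1$ and $j'\leq1$.}
\end{equation}
Otherwise one of the conjugate lines $\psi=0$ and $\overline\psi=0$ is a component of its singular locus. Both lines are then small. So is the unique line through a small point $w$ which meets them both. That line is $L\psi$, contradicting Lemma~\ref{cell}(3).

\begin{lem}
\label{dense}
If forms $G_\cC(w)$ of bounded degree are attached to the cells, then $G_{\cC_2}$ vanishes at a tuple of level $2$ with probability $o(1)$.
\end{lem}

\begin{proof}
Suppose not, and pass to a subsequence. By Lemma~\ref{inv} and~\eqref{spread}, some cell contains $P^{1-o(1)}$ tuples of level $1$, with distinct primes $\fp_1$, on a geometrically irreducible invariant surface $\Sigma$ of bounded degree. Their vectors $w$ are primitive and pairwise non-proportional.

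We claim that an irreducible curve of bounded degree contains at most $P^{2/3+o(1)}$ of these points. A line $L\psi$ contains at most one, since it is not small. On any other line through two of them, take a basis $\phi,\phi'$ of the corresponding sublattice of $\mathsf W$. Each prime $\fp_1$ that occurs divides the non-zero tame ideal $\det(\phi,\phi')\fb^{-2}\fc^{-1}$, so there are $P^{o(1)}$ points.

A curve which is not a line has a coordinate projection to $\P^2$ of degree $d\geq2$. By~\cite[Th.~3]{hb02}, a plane curve of degree $d$ has $\ll_{d,\epsilon} V^{1/d+\epsilon}$ primitive points in a box of volume $V$ with sides at least $1$. For $d=2$ the bound is $O(V^{1/3})$, by~\cite[Lemma 2.5]{bhb18}. The claim now follows from Lemma~\ref{cell}(1).

Thus $\Sigma$ is the only surface of its degree through our points. It is therefore small and defined over $\Q$. By~\eqref{rigid} it has bidegree $(1,1)$, and so is a smooth quadric. The two lines of $\Sigma$ through a small point are small. One of them is $L\psi$, which contradicts Lemma~\ref{cell}(3).
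\end{proof}

\section{Auxiliary forms}
\label{s6}

In a given cell we write $a_i(w)$ for $a_i(\nu_\cC(w))$. We write $S(w)$ for $s(\nu_\cC(w))$, multiplied by a fixed integer which clears denominators. By Lemma~\ref{cell}(4), these non-zero forms have coefficients of size $\preceq A$ and $\preceq A^2$ respectively. At every tuple we have $\fa_i\mid a_i(w)$ for $i\leq4$, and $\fa_5\mid S(w)$. In this section the size of an algebraic integer is the largest modulus of a conjugate.

The next lemma uses four of the singular fibres to make $(u:v)$ nearly small. It then uses the fifth to produce an equation.

\begin{lem}
\label{aux}
Let $\epsilon>0$. For each cell containing a tuple there are $U_1,V_1,U_2,V_2\in\cO_k[w]$, homogeneous of the same degree and with $U_1V_2\neq U_2V_1$, and a non-zero bihomogeneous polynomial $G(w;z_1,z_2)$ of height $O_\epsilon(A^\epsilon)$, such that
\[
G(w;\,U_1u+V_1v,\,U_2u+V_2v)=0
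\]
at every tuple of the cell, once $A$ is large. All the degrees are $O_\epsilon(1)$.
\end{lem}

\begin{proof}
Fix $d$ with $3/(d+1)\leq\min(\epsilon,\frac12)$, and put $\eta=1/(20d)$. We look for homogeneous $U,V$ of a large degree $N$ and $T_1,\dots,T_4$ of degree $N-2$ with
\begin{equation}
\label{pade}
U+\mu_iV=a_i(w)T_i\qquad(1\leq i\leq4).
\end{equation}
Put $n=\binom{N+3}3$ and $n'=\binom{N+1}3$. Eliminating $U$ and $V$ leaves $2n$ linear equations of height $\preceq A$ in the $4n'$ coefficients of the $T_i$. By Bombieri and Vaaler~\cite{bv}, the solution space has a basis with heights $1\leq H_1\leq H_2\leq\cdots$ whose product is $\preceq A^{2n}$.

A solution of height $H_j$ can be scaled so that $U,V$ and the $T_i$ are integral, and $U,V$ have coefficients of size $\preceq AH_j$. At a tuple, the number
\[
y=Uu+Vv=a_i(w)T_iu+V(v-\mu_iu)
\]
then has size $\preceq A^3H_j$. By~\eqref{ideals} it is divisible by $\fa=\fa_1\fa_2\fa_3\fa_4$, and $|\fa|\approx A^4$. If $H_1\leq A^{1-\eta}$, the first solution therefore has $y=0$ at every tuple. In that case we take $G=z_1$ and any admissible $U_2,V_2$.

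Otherwise $H_{n'+1}\leq A^{1+2\eta}$, provided that $N$ is large, since $n'/n\to1$. The solutions proportional over $k(w)$ to the first one span a space of dimension at most $n'$. So we obtain two solutions with $U_1V_2\neq U_2V_1$ and coefficients of size at most $C=A^{2+3\eta}$. At a tuple with $(y_1,y_2)\neq0$ we can write
\begin{equation}
\label{z}
(y_1,y_2)=\xi\,(z_1,z_2),\qquad(\xi)=\fa\mathfrak d.
\end{equation}
Here $z_1,z_2\in\cO_k$ have size at most $A^{4\eta}$, and $\mathfrak d$ is integral with $|\mathfrak d|\leq A^{4\eta}$.

Next put $R=A^{3/(d+1)}$. Consider integral $G$ of bidegree $(N',d)$ with coefficients of size at most $R$. Consider also integral $J(w)$, of the matching degree, with coefficients of size at most $RC^{d-1}$. The polynomial $G(w;V_1,V_2)-SJ$ has coefficients of size $O(RC^d)$. As $N'\to\infty$, the numbers of coefficients of $G$, of $J$ and of this polynomial tend to the ratio $(d+1):1:1$. We have
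\[
\frac{R^{d+1}\cdot RC^{d-1}}{RC^d}=A^{1-3\eta}.
\]
For large fixed $N'$, the pigeonhole principle thus gives $G\neq0$, with coefficients of size at most $2R$, and an integral $J$ such that $G(w;V_1,V_2)=SJ$.

At a tuple, $\fa_5$ divides both $u$ and $S(w)$. Hence
\[
G(w;y_1,y_2)\equiv v^dG(w;V_1,V_2)\equiv0\pmod{\fa_5}.
\]
Since $\fa_5$ is coprime to $\fa$, equation~\eqref{z} shows that $G(w;z_1,z_2)$ is divisible by an ideal $\mathfrak e$ with $|\mathfrak e|\succeq A^{1-4d\eta}=A^{0.8}$. But its size is $\preceq RA^{4d\eta}\leq A^{0.7}$. So it vanishes, as required.
\end{proof}

\begin{lem}
\label{gcd}
Let $F,F'\in\Z[w]$ be coprime homogeneous polynomials of bounded positive degree, with coefficients $A^{O(1)}$ and with $F$ primitive. For each $\epsilon>0$, the ideal $(F,F')$ contains a non-zero homogeneous polynomial of degree $O_\epsilon(1)$ with coefficients $O_\epsilon(A^\epsilon)$.
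\end{lem}

\begin{proof}
Taking powers, we may assume that both have degree $e$. Let $C$ be the largest modulus of their coefficients, which we may suppose to be large. Put $n=\binom{N+3}3$ and $n'=\binom{N-e+3}3$. Consider $JF+J'F'$, where $J,J'$ are integral and homogeneous of degree $N$, with coefficients at most $C$.

Two pairs with the same value differ by $(F'T,-FT)$. Here $T$ is integral by Gauss's lemma and has coefficients $O_N(1)$. There are therefore $\gg_NC^{2n}$ distinct values. They have size $O_N(C^2)$ and lie in a space of dimension $2n-n'$. Two of them differ by $O_N(C^{2-2n/(2n-n')})$, and this exponent tends to zero as $N\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{main}}
\label{s7}

Lemma~\ref{aux} attaches to each cell a form of bounded degree which vanishes at all its tuples of level $3$. Apply Lemma~\ref{inv} with $r=2$. Apply also Lemma~\ref{dense}, with the degree tending to infinity sufficiently slowly. We obtain, for each $A$, a cell and a non-empty set $\mathcal T$ of its tuples of level $2$ with the following properties.
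\begin{enumerate}
\item[(a)] An absolutely irreducible invariant form $Z$ of bounded degree vanishes on $\mathcal T$.
\item[(b)] Any form in $w$ alone of bounded degree vanishes on only $o(\#\mathcal T)$ members of $\mathcal T$.
\end{enumerate}
We may take $Z$ to be tame, as a factor of a tame form. By (b), its degree $d_0$ in $(u,v)$ is positive. Also $Z$ divides every form of bounded degree which vanishes on $\mathcal T$, since otherwise the resultant with respect to $(u,v)$ would contradict (b).

Suppose that $d_0\geq2$. Then $Z$ defines an extension of degree $d_0$ of the function field of $\P^1\times\P^1$ over $\overline\Q$. Let $\Sigma\subset\P^3$ be the reduced invariant surface corresponding to its branch curve. The induced extension of $\overline\Q(w)$ is ramified along every component of $\Sigma$.

For any $\epsilon>0$, the polynomial $G$ of Lemma~\ref{aux} has an irreducible factor $G_1(w;z_1,z_2)$ which corresponds to $Z$ under an invertible linear substitution over $k(w)$. This factor defines the same extension, so its discriminant vanishes on $\Sigma$. The discriminant has height $O_\epsilon(A^{2d_0\epsilon})$. Since $\epsilon$ is arbitrary, $\Sigma$ is small.

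By~\eqref{rigid}, the branch curve has bidegree at most $(1,1)$. Its complement is therefore $\P^1\times\P^1$, $\P^1\times\mathbb A^1$, $\mathbb A^2$ or a smooth affine quadric. All of these are simply connected, which contradicts $d_0\geq2$ by purity of the branch locus.

Hence $d_0=1$. We can write $Z=v_0(w)u-u_0(w)v$, where $u_0,v_0$ are coprime. Their coefficients are tame algebraic integers in a field of bounded degree, to which we extend the notation $|\cdot|$ for ideals. On $\mathcal T$ we have
\begin{equation}
\label{section}
(u_0(w),v_0(w))=\xi\,(u,v),
\end{equation}
where $\xi$ is integral up to a bounded denominator.

Write $S=nF$ with $n\in\Z$ and $F$ primitive. By Lemma~\ref{choice}(1), $F$ defines a smooth curve of bidegree $(2,2)$ in $\P^1\times\P^1$, and so is absolutely irreducible. We claim that $n$ is small. Fix a tuple in $\mathcal T$. Then $n$ divides $S(w)$, which is a small multiple of $s$. Let $p>(\log A)^3$ divide $s$. By Lemma~\ref{choice}(2) we have $p\nmid\iota D$. So over $\overline{\mathbb F}_p$ the map $\nu_\cC$ is the Segre map onto the smooth quadric $q_\beta=0$. The form $s$ does not vanish on this quadric, again by Lemma~\ref{choice}(2), and therefore $p\nmid n$. The claim now follows from~\eqref{generic}. Thus $F(w)/s$ is small at every tuple.

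Let $F'$ be either $u_0$ or $v_0$, and suppose that $F\nmid F'$. Apply Lemma~\ref{gcd} to $F$ and the norm of $w_1F'$ down to $\Q$. By (b), the resulting polynomial is non-zero at some tuple of $\mathcal T$. At that tuple
\begin{equation}
\label{smallgcd}
|(F(w),F'(w))|\preceq A^{1/2}.
\end{equation}

If $F\nmid u_0$, take $F'=u_0$. By~\eqref{ideals} and~\eqref{section}, the ideal $\fa_5$ divides both $u_0(w)$ and $nF(w)$. This contradicts~\eqref{smallgcd}, because $|\fa_5|\approx A$.

If $F\mid u_0$, take $F'=v_0$. Gauss's lemma gives $F(w)\mid\xi u$. Since $\xi\mid v_0(w)$, the bound~\eqref{smallgcd} yields $|(F(w),u)|\succeq A^{3/2}$. This contradicts $(s,u)=\fa_5$.

Both cases are impossible, and Theorem~\ref{main} follows.

\section{Proof of Theorem~\ref{markoff}}
\label{s8}

The hypothesis implies that $m\neq0,4$, so the surface is smooth. The plane $x_0=0$ cuts out three rational lines. The planes $x_1=\tau x_0$ cut out the conics
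\[
x_2^2+x_3^2-\tau x_2x_3=(m-\tau^2)x_0^2.
\]
These are singular for $\tau=\pm2$ and $\tau=\pm\sqrt m$. In each case the two components are defined over $\Q(\tau,\sqrt{m-4})$, and they are conjugate over $\Q(\tau)$ because $m-4$ is not a square in $\Q(\sqrt m)$. The geometric Picard group is spanned over $\Q$ by the three rational lines and the four differences $E_i-E_i'$. Each difference has Galois average zero. So the Picard rank is $3$, and Theorem~\ref{main} applies.

\end{document}
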